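\documentclass{amsproc}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}\newcommand{\BQ}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ve}{\varepsilon}\newcommand{\nd}{\,\mathrm d}
\newcommand{\CK}{\mathcal K}\newcommand{\CP}{\mathcal P}\newcommand{\CR}{\mathcal R}
\newcommand{\CE}{\mathcal E}\newcommand{\CH}{\mathcal H}\newcommand{\CX}{\mathcal X}
\newcommand{\FM}{\mathfrak M}\newcommand{\FO}{\mathfrak O}\newcommand{\FB}{\mathfrak B}
\newcommand{\fd}{\mathfrak d}\newcommand{\fm}{\mathfrak m}
\def\sumx{\sideset{}{^\star}\sum}
\newtheorem{thm}{Theorem}\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Subconvexity at Special Points]{Uniform Subconvexity for $\GL_3\times\GL_2$ $L$-functions, Including the Special Points}
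\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a fixed Hecke--Maass cusp form for $\SL_3(\BZ)$. We prove a bound for $L(1/2+it,\phi\times f)$ that is subconvex in the analytic conductor, uniformly for all real $t$ and all Hecke cusp forms $f$ for $\SL_2(\BZ)$. In particular, at the special points we obtain $L(1/2+it_j,\phi\times u_j)\ll t_j^{3/4-\delta}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Backgrounds}
Let $u_j$ run over the Hecke--Maass cusp forms for $\SL_2(\BZ)$, with Laplace eigenvalues $1/4+t_j^2$ and Hecke eigenvalues $\lambda_j(n)$. Values of $L$-functions at the special point $s_j=1/2+it_j$ have been studied since Phillips and Sarnak \cite{PS} related them to the dissolution of cusp forms. The basic tool is the large sieve for $\lambda_j(n)n^{it_j}$ of Deshouillers--Iwaniec \cite{DI2} and Luo \cite{Luo}. It was carried over to the Picard group by Qi \cite{Qi1} and recently sharpened by Qi and Qiao \cite{QQ}.

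Fix a Hecke--Maass cusp form $\phi$ for $\SL_3(\BZ)$. At $s_j$ the conductor of $L(s,\phi\times u_j)$ falls from $t_j^6$ to $t_j^3$, so the convexity bound is $t_j^{3/4+\ve}$. Answering a question that Venkatesh raised at a workshop on subconvexity, Young \cite{Y1} proved the case $\varDelta=X$ of
\begin{equation}\label{eq:moment}
\sum_{X<t_j\le X+\varDelta}|L(s_j,\phi\times u_j)|^2\ll \varDelta X^{1+\ve}.
\end{equation}
Chandee and Li \cite{CL} obtained the analogue for $\GL_4$, and Qi \cite{Qi2} proved \eqref{eq:moment} for $\sqrt X\le\varDelta\le X$. The endpoint $\varDelta=\sqrt X$ returns exactly the convexity bound. It is singled out in \cite{Qi2,QQ} as a natural barrier in the subconvexity problem for these values.

Away from the special point, subconvex bounds for $L(1/2+it,\phi\times u_j)$ are due to Li \cite{Li} for self-dual $\phi$, and to Munshi \cite{Mu2}, Kumar \cite{Ku}, Huang \cite{Hu} and Han \cite{Han}, among others, in general. Huang's uniform bound $(t_j+|t|)^{27/20+\ve}$ is subconvex only if $||t|-t_j|>t_j^{4/5+\ve}$. Nelson's results in higher rank \cite{Ne} also exclude a drop of the conductor. When the fixed form is on $\GL_2$, full uniformity was achieved by Michel and Venkatesh \cite{MV}.

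Here we break convexity for $\GL_3\times\GL_2$ in the whole archimedean range.

\subsection{Notation}
Let $A(m,n)$ be the Fourier coefficients of $\phi$, with $A(1,1)=1$, as in \cite{Go}. Let $f$ be a Hecke cusp form for $\SL_2(\BZ)$ with Hecke eigenvalues $\lambda(n)$. It is either a Maass form of Laplace eigenvalue $1/4+t_f^2$, or a holomorphic form of weight $k$, in which case we put $t_f=i(k-1)/2$. For real $t$ set
\[
T=(1+|t+t_f|)(1+|t-t_f|).
\]
The analytic conductor of $L(1/2+it,\phi\times f)$ is $\asymp T^3$.

Write $e(x)=\exp(2\pi ix)$, and let $S(m,n;c)$ be the Kloosterman sum. A star restricts a sum to reduced residues, and $\|x\|$ is the distance from a real number $x$ to $\BZ$. For a sequence $\alpha$, let $\|\alpha\|$ be its $\ell^2$ norm and $\widehat\alpha(\theta)=\sum\alpha_me(m\theta)$. Periodic functions and sets are integrated over one period. A function $w$ supported in a fixed compact subset of $(0,\infty)$ is \emph{$J$-smooth} if $w^{(j)}\ll_jJ^j$ for all $j\ge0$; likewise in several variables.

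All parameters are at most $T^{O(1)}$. Errors that are $O(T^{-A})$ for every $A$ are called negligible and usually omitted. The letter $\ve$ denotes an arbitrarily small positive number, not always the same. Implied constants may depend on $\phi$, on $\ve$, and on the constants $\eta,\varrho$ below. Those in exponents are absolute.

\subsection{Main Results}

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for all $f$ and all real $t$,
\[
L(1/2+it,\phi\times f)\ll_\phi T^{3/4-\delta}.
\]
\end{thm}

\begin{cor}
We have $L(1/2+it_j,\phi\times u_j)\ll_\phi t_j^{3/4-\delta}$.
\end{cor}

Neither self-duality nor any unproved hypothesis is assumed. The value of $\delta$ given by the proof is very small, and we do not compute it. We work at full level over $\BQ$ and do not treat the Gaussian setting of \cite{Qi1}.

Theorem \ref{thm:main} is deduced in \S\ref{sec:deduce} from the following estimate.

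\begin{thm}\label{thm:sum}
There is an absolute $\delta_0>0$ such that, for $T^{3/2-\delta_0}\le N\le T^{3/2+\delta_0}$ and $1$-smooth $w$ supported in $[1,2]$,
\[
S:=\sum_nA(1,n)\lambda(n)n^{-it}w(n/N)\ll N^{1-\delta_0}.
\]
\end{thm}

\subsection{Setup}
We may assume that $T$ is large. We choose, in this order, a large constant $B$, a small constant $\varrho>0$, and a much smaller constant $\eta>0$. Suppose that $T^{3/2-\eta}\le N\le T^{3/2+\eta}$, and put
\begin{gather*}
K=T^\eta,\qquad Z=K^B,\qquad V=Z^9,\qquad R=T^\varrho,\\
H=\frac NV,\qquad C=Z\sqrt H,\qquad C_1=\frac N{TZ},\qquad P=\frac C{C_1}.
\end{gather*}
We write $X\lesssim Y$ for $X\ll T^{O(\eta)}Y$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Thus $P\approx T^{1/4}$, $C_1\approx P^2$ and $C\approx P^3$. The symbol $\lesssim$ may hide powers of $Z$, but the exponent in $K^{O(1)}$ is always independent of $B$. A weight is \emph{tame} if it is $T^{O(\eta)}$ times a $T^{O(\eta)}$-smooth function. Note that
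\begin{equation}\label{eq:P}
P^2T/N=Z^4T^3/(N^2V)\le Z^{-4}.
\end{equation}

Let $\CP$ be the set of products $q=pr$ of primes with $P/R<p\le2P/R$ and $R<r\le2R$. A non-zero integer $c\ll T^{O(1)}$ has $O(1)$ divisors in $\CP$, so
\[
\nu(c):=\Big(\sum_{q\in\CP}\frac1q\Big)^{-1}\sum_{q\in\CP,\ q\mid c}1\ll T^\ve.
\]
Fix non-negative $\omega\in C_c^\infty(1,2)$ and $\upsilon\in C_c^\infty(-1,1)$ with $\int y\omega(y)\nd y\int\upsilon=\pi^2/6$, and fix $w_0\in C_c^\infty(1/2,4)$ equal to $1$ on $[1,2]$. Define
\begin{gather*}
F(\theta)=\sum_nA(1,n)w\Big(\frac nN\Big)e(n\theta),\qquad
G(\theta)=\sum_n\lambda(n)n^{-it}w_0\Big(\frac nN\Big)e(-n\theta),\\
I(\theta)=\frac1{Z^2}\sum_{c\ge1}\nu(c)\,\omega\Big(\frac cC\Big)\sum_{(a,c)=1}\upsilon\Big(H\Big(\theta-\frac ac\Big)\Big).
\end{gather*}
Then $S=\int FG$. We shall work with $\widetilde S=\int FGI$.

\subsection{Strategy for the Proof of Theorem \ref{thm:sum}}
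Theorem \ref{thm:sum}, with $\delta_0=\eta/20$, is immediate from the next two propositions.

\begin{prop}\label{prop:circle}
We have $S=\widetilde S+O(NK^{-1/3})$.
\end{prop}

\begin{prop}\label{prop:tilde}
We have $\widetilde S\ll NK^{-1/8}$.
\end{prop}

The Vorono\"i formulae turn $\widetilde S$ into a sum roughly of the shape
\[
\sum_{m\approx P^3}\ \sum_{n\approx P^4}\ \sum_{c\approx P^3}\nu(c)A(m,1)\lambda(n)(n/c^2)^{it}e(m\bar n/c),
\]
for which the large sieve gives only $\widetilde S\lesssim N$. We write $c=c_1q$ with $q\in\CP$ and apply Cauchy's inequality with $n$ and $c_1$ outside. The diagonal is acceptable if $c_1<N/T$, while our proof of Proposition \ref{prop:circle} needs $q^2<N/T$. For $V=1$ and $N=T^{3/2}$ these conditions are incompatible. However, widening the arcs by the factor $V$ shrinks $q$ without lengthening the $n$-sum, and this makes room for both.

The off-diagonal terms are the main difficulty. By a \emph{$\GL_3$ sum} we mean a function $u(\theta)=u_0(\pm l\theta)$, where $l\lesssim1$ is a positive integer and
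\[
u_0(\theta)=\frac1{\sqrt M}\sum_mA(m,1)w(m/M)e(m\theta),\qquad M\approx P^3,\quad w\text{ tame}.
\]

\begin{prop}\label{prop:off}
Let $u,v$ be $\GL_3$ sums, $L\approx P^2$, and $h$ an integer with $0<|h|\lesssim1$. Let $W_{q,q'}$ be uniformly tame weights. Then, for an absolute $\delta_1>0$,
\[
\sum_{\substack{q,q'\in\CP\\(q,q')=1}}\frac1{\sqrt{qq'}}\bigg|\sum_cW_{q,q'}\Big(\frac cL\Big)\sumx_{n\,(cqq')}e\Big(\frac{hn}{cqq'}\Big)u\Big(\frac{\bar n}{cq}\Big)\overline{v\Big(\frac{\bar n}{cq'}\Big)}\bigg|\lesssim P^6R^{-\delta_1}.
\]
\end{prop}

These are sums of Kloosterman sums of level $qq'$, and the spectral large sieve \cite{DI1} would give $P^6$. That bound can be attained only if $u(q'\theta)\overline{v(q\theta)}$ behaves like an automorphic function on $\Gamma_0(qq')$. We exclude this by showing that the vectors $(u((\xi-j)/r))_{j\,(r)}$ point in many directions after reduction by $\SL_2(\BZ)$. Here the small prime $r$ and the automorphy of $\phi$ are used again.

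The circle method with a flexible set of moduli is Jutila's \cite{Ju}. Its use with factorable moduli, the lowering of the conductor, and the collapse of the character sum to $e(m\bar n/c)$ come from Munshi \cite{Mu1,Mu2}. Keeping one factor of the modulus outside Cauchy's inequality is familiar from the dispersion method; see \cite{Zh}. Our use of Poincar\'e series goes back to Selberg and is close in spirit to \cite{GM}. Representations of $\SL_2(\BZ/q\BZ)$ are applied to Kloosterman sums in \cite{Pa}.

\section{Vorono\"i Summation Formulae}

Let $\psi\in C_c^\infty(0,\infty)$ have Mellin transform $\widetilde\psi$, and let $(d,c)=1$. The Vorono\"i formulae for $\GL_2$ and $\GL_3$ (see \cite{MS}) can be written as
\begin{gather}
\sum_n\lambda(n)e\Big(-\frac{\bar dn}c\Big)\psi(n)=\sum_{n\ne0}\frac{\lambda(|n|)}{\sqrt{|n|}}e\Big(\frac{dn}c\Big)\psi^\flat\Big(\frac n{c^2}\Big),\label{eq:V2}\\
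\sum_nA(1,n)e\Big(\frac{\bar dn}c\Big)\psi(n)=\frac1{\sqrt c}\sum_{k\mid c}\sum_{m\ne0}\frac{A(|m|,k)}{\sqrt{|m|}}S\Big(d,m;\frac ck\Big)\psi^\sharp\Big(\frac{k^2m}{c^3}\Big).\label{eq:V3}
\end{gather}
Here, for $\natural\in\{\flat,\sharp\}$ and $y>0$,
\begin{equation}\label{eq:Mellin}
\psi^\natural(\pm y)=\frac1{2\pi i}\int_{(0)}\gamma^\natural_\pm(s)\widetilde\psi(1/2-s)y^{-s}\nd s.
\end{equation}
The functions $\gamma^\natural_\pm$ are linear combinations of the archimedean gamma quotients of $f$ or $\phi$ and of their twists by the sign character. By the bounds of Kim and Sarnak \cite{KS} they are holomorphic for $\operatorname{Re}s\ge-1/8$. By Stirling's formula, for fixed $\sigma\ge-1/8$,
\[
\gamma_\pm^\flat(\sigma+i\tau)\ll\{(1+|\tau+t_f|)(1+|\tau-t_f|)\}^\sigma,\qquad \gamma_\pm^\sharp(\sigma+i\tau)\ll(1+|\tau|)^{3\sigma}.
\]
Nothing else about them will be used.

\begin{lem}\label{lem:H}
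Let $w$ be $J$-smooth, $1\le J\le U$ and $|x|\le U/X$. Consider either
\begin{itemize}
\item[$(\sharp)$] $\psi_x(z)=w(z/X)e(xz)$, $\ \Phi_x=\psi_x^\sharp$, $\ Y=U^3/X$; or
\item[$(\flat)$] $\psi_x(z)=w(z/X)e(-xz)z^{-it}$, $\ \Phi_x(y)=|y|^{-it}\psi_x^\flat(y)$, $\ Y=TU/X$, $\ U\le T$.
\end{itemize}
Then $\Phi_x(y)$ is negligible, and decays rapidly, for $|y|>T^\ve Y$. Moreover,
\begin{gather}
(y\partial_y)^j\Phi_x(y)\ll_jU^{j+2}\sqrt X\,(|y|/Y)^{1/8},\label{eq:H1}\\
\int\Big|\int g(x)\Phi_x(y)\nd x\Big|^2\frac{\mathrm dy}{|y|}\ll\int|g(x)|^2\nd x,\label{eq:H2}\\
\int_{|x|\le U/X}\Big|\sum_ja_j\Phi_x(y_j)\Big|^2\nd x\ll\sum_\pm\int_{|\tau|\le T^\ve U}\Big|\sum_{\pm y_j>0}a_j|y_j|^{i\tau}\Big|^2\nd\tau.\label{eq:H3}
\end{gather}
For each fixed $x$, the integrand on the left of \eqref{eq:H3} is at most $O(X)$ times the right-hand side.
\end{lem}

\begin{proof}
In case $(\flat)$ first replace $s$ by $s-it$ in \eqref{eq:Mellin}. At $s=\sigma+i\tau$ the Mellin transform is then $O(X^{1/2-\sigma}(1+|\tau|/U)^{-A})$ for every $A$. Changing $t$ by $\tau$ changes $T$ to a number between $T(1+|\tau|)^{-2}$ and $T(1+2|\tau|)+\tau^2$. Moving the contour far to the right gives the first claim, and moving it to $\sigma=-1/8$ gives \eqref{eq:H1}.

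On $\sigma=0$ the functions $\gamma_\pm^\natural$ are bounded. The operator with kernel $\Phi_x(y)$ is thus composed of a Fourier transform, Mellin transforms and bounded multipliers. Plancherel's theorem gives \eqref{eq:H2}, and also \eqref{eq:H3} after truncation at $|\tau|\le T^\ve U$. The last claim follows from Cauchy's inequality in $\tau$.
\end{proof}

\section{Quadratic Forms and Large Sieve}

\subsection{Bounds for the Coefficients}
We have $A(m,n)\ll(mn)^{5/14+\ve}$ by \cite{KS}, and
\begin{equation}\label{eq:RS}
\sum_{n\le X}|A(1,n)|^2\ll X,\quad\sum_{n\le X}\lambda(n)^2\ll XT^\ve,\quad\sum_{n\le X}A(n,1)e(n\theta)\ll X^{3/4+\ve}
\end{equation}
by Rankin--Selberg theory, Iwaniec \cite{Iw}, and Miller \cite{Mi}. The last bound is uniform in $\theta$. The Hecke recurrence of order three at each prime gives
\begin{equation}\label{eq:Hecke}
A(gm,k)=\sum_{l\mid((gk)^2,m)}b_lA(m/l,1),\qquad b_l=b_l(g,k)\ll(gk)^{O(1)}.
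\end{equation}
For a sequence $\alpha$ write $\alpha^{(g)}_m=\alpha_{gm}$. If $|\alpha_m|\le|A(|m|,k)|/\sqrt{|m|}$ and $\alpha$ is supported on $0<|m|\le T^{O(1)}$, then multiplicativity gives
\begin{equation}\label{eq:alpha}
\|\alpha^{(g)}\|^2\ll T^\ve(gk)^{5/7}/g.
\end{equation}

\subsection{Kloosterman Transforms}
M\"obius inversion of the condition $(d,k)=1$ shows that, for $(d_0,c)=1$,
\begin{equation}\label{eq:lift}
\sumx_{\substack{d\,(kc)\\d\equiv d_0\,(c)}}e\Big(\frac{nd}{kc}\Big)=\sum_{\substack{k_1k_2=k\\(k_1,c)=1,\ k_2\mid n}}\mu(k_1)k_2\,e\Big(\frac{(n/k_2)\bar k_1d_0}c\Big).
\end{equation}
For any integer $d$ put $\CK(\alpha;d,c)=c^{-1/2}\sum_m\alpha_mS(d,m;c)$. By \eqref{eq:lift},
\begin{equation}\label{eq:Klift}
\CK(\alpha;ld,lc)=\frac1{\sqrt l}\sum_{\substack{l_1l_2=l\\(l_1,c)=1}}\mu(l_1)l_2\,\CK(\alpha^{(l_2)};\bar l_1d,c).
\end{equation}

\begin{lem}\label{lem:LS}
If $\alpha$ is supported on $0<|m|\le M$, then
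\begin{gather}
\sum_{\substack{c\le Q\\r\mid c}}\sum_{d\,(c)}|\CK(\alpha;d,c)|^2=\sum_{\substack{c\le Q\\r\mid c}}\ \sumx_{a\,(c)}|\widehat\alpha(a/c)|^2\ll(Q^2/r+M)\|\alpha\|^2,\label{eq:LS1}\\
\sum_{c\le Q/l}\sum_{d\,(c)}|\CK(\alpha;ld,lc)|^2\ll l^{\ve-1}\sum_{g\mid l}(g^2Q^2/l^2+gM)\|\alpha^{(g)}\|^2.\label{eq:LS2}
\end{gather}
If $\alpha_m$ is replaced by $\alpha_m|m|^{i\tau}$ and the left-hand sides are integrated over $|\tau|\le U$, where $U\ge1$, the same bounds hold with $UQ^2$ in place of $Q^2$.
\end{lem}

\begin{proof}
The identity is Parseval's. The fractions in \eqref{eq:LS1} are $r/Q^2$-spaced, so the inequality is the large sieve. Its hybrid form follows from Gallagher's lemma \cite{Ga}. For \eqref{eq:LS2} combine these with \eqref{eq:Klift}.
\end{proof}

\subsection{Mean Values of $\GL_3$ Exponential Sums}
In this subsection let $F(\theta)=\sum A(1,n)w(n/X)e(n\theta)$ with a $J$-smooth $w$. Write \eqref{eq:V3} as $F(\bar d/c+x)=\sum_{k\mid c}F_k(d,c;x)$. The terms $F_k$ make sense for every integer $d$.

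\begin{lem}\label{lem:mean}
Let $r$ be $1$ or a prime, $U\ge J$ and $K_0\ge1$. Then
\[
\sum_{\substack{c\le Q\\r\mid c}}\sum_{d\,(c)}\int_{|x|\le U/X}\Big|\sum_{k\mid c,\ k\ge K_0}F_k(d,c;x)\Big|^2\nd x\ll\frac{T^\ve}{K_0^{2/7}}\Big(\frac{UQ^2}r+\frac{(QU)^3}X\Big).
\]
For fixed $x$, without the integral, the same holds with an extra factor $X$.
\end{lem}

\begin{proof}
We may restrict to $k^2|m|\le T^\ve(QU)^3/X$. Move the sum over $k$ outside the square by the divisor bound. The modulus $c/k$ is a multiple of $r/(r,k)$. By \eqref{eq:H3}, \eqref{eq:LS1} and \eqref{eq:alpha}, each $k$ contributes $T^\ve(r,k)k^{-9/7}$ times the expression in parentheses. Finally, $\sum_{k\ge K_0}(r,k)k^{-9/7}\ll K_0^{-2/7}$.
\end{proof}

Define the major arcs
\[
\FM(L,K_0)=\big\{\xi:\ \|c\xi\|\le L^{-1/2}\text{ for some }1\le c\le\sqrt L/K_0\big\}.
\]
By Dirichlet's theorem, every $\xi\notin\FM(L,K_0)$ has a reduced approximant $a/c$ with $\sqrt L/K_0<c\le\sqrt L$ and $|c\xi-a|\le L^{-1/2}$.

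\begin{cor}\label{cor:major}
Let $r$ be $1$ or a prime, and $rL\le JX$. Then
\[
\int_{r\theta\in\FM(L,K_0)}\ \sup_{|\sigma|\le J/X}|F(\theta+\sigma)|^2\nd\theta\ll T^\ve J^{O(1)}X\big(K_0^{-1}+XL^{-3/2}\big).
\]
\end{cor}

\begin{proof}
The functions $F(\theta+\sigma)$ and $F'(\theta+\sigma)/X$ are sums of the same type as $F$, so Sobolev's inequality removes the supremum. The arcs with $c\asymp Q$ consist of points within $O(1/(rQ\sqrt L))$ of a reduced fraction with denominator $cr$ or $c$. Lemma \ref{lem:mean} with $U\asymp J^2X/(rQ\sqrt L)$ bounds their contribution by $T^\ve J^6(XQ/\sqrt L+X^2L^{-3/2})$. Now sum over dyadic $Q\le\sqrt L/K_0$.
\end{proof}

\section{Application of Kuznetsov}

The next lemma says that the coefficients of $\phi$ do not correlate with $\GL_2$ forms of small level. Let $S_\chi(m,n;c)=\sum^\star_{x\,(c)}\chi(x)e((mx+n\bar x)/c)$.

\begin{lem}\label{lem:Kuz}
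Let $J\ge T^\ve$, $\ q,k\le J$ and $M_1,M_2\le JQ$. Let $\chi$ be a character modulo $q$, and let $\Omega$ be $J$-smooth. Then
\[
\sum_{q\mid c}\sum_{m,n}\frac{A(m,k)\overline{A(n,k)}}{\sqrt{mn}}S_\chi(m,n;c)\,\Omega\Big(\frac m{M_1},\frac n{M_2},\frac cQ\Big)\ll J^{O(1)}Q^{9/5}.
\]
\end{lem}

\begin{proof}
Separate $m$, $n$ and $4\pi\sqrt{mn}/c$ by Mellin inversion, and apply the Kuznetsov formula of level $q$ with nebentypus \cite[\S4]{Dr}. The Bessel transforms decay rapidly once the spectral parameter or weight exceeds $J^{O(1)}$. By Selberg's bound they are $O(J^{O(1)}(Q/\sqrt{M_1M_2})^{1/2})$ throughout.

We can choose orthonormal bases, in both the discrete and the continuous spectrum, whose normalized coefficients in the remaining range have the form
\[
\sum_{d\mid(q,m)}\xi_d\lambda_\pi(m/d),\qquad\xi_d\ll J^{O(1)}.
\]
Here $\pi$ is a cuspidal or Eisenstein newform of level dividing $q$; see \cite{BM,Hum,Y2}. The series $\sum_mA(dm,k)\lambda_\pi(m)m^{-s}$ equals $L(s,\widetilde\phi\times\pi)$ times an Euler product that is holomorphic and $O(J^{O(1)})$ for $\operatorname{Re}s\ge9/10$; compare \eqref{eq:Euler}. This $L$-function is entire, since $\phi$ is cuspidal.

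By the convexity bound, the sums over $m$ and $n$ are therefore $O(J^{O(1)}M_1^{2/5})$ and $O(J^{O(1)}M_2^{2/5})$. The total is $\ll J^{O(1)}Q^{3/2}(M_1M_2)^{3/20}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:deduce}

Assume Theorem \ref{thm:sum}, with $\delta_0<1/10$ as we may. A computation with the Satake parameters gives
\begin{equation}\label{eq:Euler}
\sum_n\frac{A(1,n)\lambda(n)}{n^s}=L(s,\phi\times f)\prod_pE_p(s),\qquad E_p(s)=1-\frac{A(p,1)}{p^{2s}}+\frac{\lambda(p)}{p^{3s}}.
\end{equation}
Let $p_0$ be a large absolute constant and $E=\prod_{p\le p_0}E_p$. Then $\prod_{p>p_0}E_p(s)^{-1}=\sum g(k)k^{-s}$ with $\sum|g(k)|k^{-9/10}\ll1$.

Let $X=T^{3/2+\delta_0/10}$ and $|s-1/2-it|\le1/\log T$. Let $w_1$ be a smooth function of compact support, equal to $1$ near $0$. Mellin inversion, with the convexity bound on the imaginary axis, gives
\[
E(s)L(s,\phi\times f)=\sum_{k,n}\frac{g(k)A(1,n)\lambda(n)}{(kn)^s}w_1\Big(\frac{kn}X\Big)+O(T^{3/2+\ve}X^{-1/2}).
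\]
By Theorem \ref{thm:sum} and the trivial bound from \eqref{eq:RS}, we have $S\ll N^{9/10}T^{3/20-\delta_0/10+\ve}$ for every $N\ll X$. After a dyadic partition of the $n$-sum, the double sum is thus $O(X^{2/5}T^{3/20-\delta_0/10+\ve})$. Hence $E(s)L(s,\phi\times f)\ll T^{3/4-\delta_0/20+\ve}$.

The function $E$ is a product of $O(1)$ factors $1-zp^{-s}$ with $z\ll1$. So $|E|\gg T^{-\ve}$ on some circle of radius at most $1/\log T$ about $1/2+it$. The maximum principle completes the proof.

\section{Proof of Proposition \ref{prop:circle}}

\subsection{A Variance Estimate in Thin Sectors}

\begin{lem}\label{lem:sector}
Let $\xi(m,n)\ll1$ be supported on coprime pairs $m,n\ll KZ$, and put
\[
D(c,d)=Z^{-2}\sum_{m,n}\xi(m,n)\big(\nu(mc+nd)-1\big).
\]
For $0\le\vartheta\le1$, the sum of $|D(c,d)|^2$ over coprime $c,d$ with $\sqrt H/K<c\le\sqrt H$ and $|d/c-\vartheta|\le V/T$ is $O(T^\ve K^4Z^{-2}N/T)$.
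\end{lem}

\begin{proof}
Put $\mathcal A=N/T$. The points lie in the convex body $\mathcal C=\{|c|\le\sqrt H,\ |d-\vartheta c|\le\sqrt HV/T\}$, of area $4\mathcal A$. In suitable coordinates $(x_1,x_2)$ on $\BZ^2$, there is a box $\mathcal B=\{|x_i|\le X_i\}$ with $X_1\ge X_2$ that contains $\mathcal C$ and lies in a bounded dilate of $\mathcal C$. Thus $X_1X_2\asymp\mathcal A$. We discard the at most two primitive points with $x_2=0$, and may assume $X_2\ge1$.

If the form $\ell=mc+nd$ vanishes at a non-zero integral point of $\mathcal B$, then $|m+\vartheta n|\lesssim T^{-1/4}$. Two independent such pairs would have determinant less than $1$. So this happens for at most one pair $\pm(m,n)$, which we discard as well. Now $\nu(\ell(x))\ll T^\ve$ at all non-zero integral points of $\mathcal B$.

By positivity, extend the sum to all these points if $X_2>Z^2$, and to those with $x_2\ne0$ otherwise. Open the square. The pairs $\ell'=\pm\ell$ contribute $O(T^\ve K^2Z^{-2}\mathcal A)$. For the other pairs $\det(\ell,\ell')$ is coprime to every $q\in\CP$, and it suffices to prove
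\begin{equation}\label{eq:corr}
\sum_x\big(\nu(\ell(x))-1\big)\big(\nu(\ell'(x))-1\big)\ll T^\ve\mathcal AZ^{-2}.
\end{equation}

Suppose that $X_2\le Z^2$, and fix $x_2\ne0$. The conditions $q\mid\ell(x)$, $q'\mid\ell'(x)$ define one class of $x_1$ modulo $qq'$ if $(q,q')=(q,\ell(1,0))=(q',\ell'(1,0))=1$, and none otherwise. So the sum of $\nu(\ell)\nu(\ell')$ over $x_1$ is $2X_1+O(T^\ve(X_1/R+P^2))$. The same holds for $\nu(\ell)$, $\nu(\ell')$ and $1$. Now \eqref{eq:corr} follows from \eqref{eq:P}.

Suppose that $X_2>Z^2$. The same conditions define a lattice of index $qq'$. It has $4X_1X_2/qq'+O(1/\lambda)$ points in $\mathcal B$, where $\lambda\ll P/\sqrt{\mathcal A}\le Z^{-2}$ is its first minimum in the norm $|\cdot|_{\mathcal B}$ with unit ball $\mathcal B$. A non-zero point of $\mathcal B$ lies in $O(1)$ of these lattices. Hence the errors add up to
\[
\ll\sum_{0<|x|_{\mathcal B}\ll Z^{-2}}|x|_{\mathcal B}^{-1}\ll\mathcal AZ^{-2}+X_1\log T\ll T^\ve\mathcal AZ^{-2}.
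\]
The sums with one factor $\nu$, or none, are treated in the same way, and the main terms cancel.
\end{proof}

\subsection{Completion of the Proof}
Farey fractions of order $2C$ are $1/4C^2$-spaced, so $I\ll T^\ve$. By Corollary \ref{cor:major} and \eqref{eq:RS}, the set $\FM=\FM(H,K)$ contributes $O(T^\ve NK^{-1/2})$ to $\int FG(1-I)$. By Cauchy's inequality it remains to show that
\begin{equation}\label{eq:cover}
\int_{\theta\notin\FM}|G(\theta)|^2|I(\theta)-1|^2\nd\theta\ll T^\ve N/K.
\end{equation}

Write $\theta=a/c+x$ with $\sqrt H/K<c\le\sqrt H$ and $|x|\le K/H$. Let $ad-bc=1$ with $0<d\le c$. Every reduced fraction has the form $(ma+nb)/c'$ with $c'=mc+nd$ and $(m,n)=1$. Thus
\[
I(\theta)=\frac1{Z^2}\sum_{(m,n)=1}\xi(m,n)\nu(c'),\qquad\xi(m,n)=\omega\Big(\frac{c'}C\Big)\upsilon\Big(Hx+\frac{Hn}{cc'}\Big).
\]
The weight $\xi$ is supported on $m,n\ll KZ$ and has integral $\pi^2Z^2/6$. As a function of $m/Z$, $n/Z$, $c/\sqrt H$, $d/\sqrt H$ and $Hx$, its first derivatives are $O(K^{O(1)})$. So replacing $\nu$ by $1$ gives $1+O(K^{O(1)}Z^{-1}\log Z)$. Rounding the last three variables to a grid of mesh $K^{-O(1)}$, we get
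\[
|I(\theta)-1|^2\ll K^{-1}+\sum_D|D(c,d)|^2,
\]
where $D$ runs over a fixed set of $K^{O(1)}$ functions as in Lemma \ref{lem:sector}.

By \eqref{eq:V2} and Lemma \ref{lem:H} with $U=KV$, the integral of $|G(a/c+x)|^2$ over $|x|\le K/H$ is $\ll\Theta(d/c)+\Theta(-d/c)$, where
\[
\Theta(\vartheta)=\int h_0\Big(\frac\tau{T^\ve KV}\Big)\Big|\sum_{n\le T^{1+\ve}K}\lambda(n)n^{-1/2+it+i\tau}e(n\vartheta)\Big|^2\nd\tau.
\]
Here and later $h_0\ge0$ is a fixed even Schwartz function with $h_0\ge1$ on $[-1,1]$ and $\widehat h_0$ supported in $[-1,1]$. So $\Theta$ is a non-negative trigonometric polynomial of degree $O(T/V)$ and of integral $O(T^\ve KV)$. By Bernstein's inequality, its maxima on consecutive intervals of length $V/T$ add up to $O(T^\ve KT)$.

Applying Lemma \ref{lem:sector} on each interval, we bound the integral in \eqref{eq:cover} by $T^\ve N(K^{-1}+K^{O(1)}Z^{-2})$. This suffices when $B$ is large.

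\section{Reductions before Cauchy and Poisson}

We have
\[
\widetilde S=\frac1{Z^2}\sum_c\nu(c)\,\omega\Big(\frac cC\Big)\sumx_{d\,(c)}\int\upsilon(Hx)F\Big(\frac{\bar d}c+x\Big)G\Big(\frac{\bar d}c+x\Big)\nd x.
\]
Apply \eqref{eq:V2}, \eqref{eq:V3} and Lemma \ref{lem:H} with $U=V$. The dual sums may be truncated smoothly at
\[
|n|\le N^\star=T^{1+\ve}Z^2,\qquad k^2|m|\le M^\star=T^\ve(CV)^3/N\approx P^3.
\]
By the \emph{mass} of a function of $(c,d,x)$ we mean the square of its modulus, summed over $c,d$ and integrated over $|x|\le1/H$. By \eqref{eq:H3} and Lemmas \ref{lem:LS} and \ref{lem:mean}, both $F$ and $G$ have mass $O(T^\ve VC^2)=O(T^\ve Z^2N)$. We simplify $\widetilde S$ in three steps, estimating the errors by Cauchy's inequality.

\medskip
Step 1: Discard $k>K$. By Lemma \ref{lem:mean} this costs $O(T^\ve NK^{-1/7})$. Also discard, smoothly, the terms with $|n|\le TK^{-B'}$ or $|m|\le P^3K^{-B'}$. Taking \eqref{eq:Mellin} on $\operatorname{Re}s=-1/8$ and using \eqref{eq:LS1}, we see that they have mass $\lesssim NK^{-B'/4}$, with an exponent in $\lesssim$ independent of $B'$. So they cost $O(N/K)$ for a large constant $B'$.

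\medskip
Step 2: Replace $c$ by $kc$, noting that $\nu(kc)=\nu(c)$. The factor $F_k$ now depends only on $d$ modulo $c$. Apply \eqref{eq:lift} to $e(nd/kc)$, replace $d$ by $k_1d$, and use $S(k_1d,m;c)=S(d,k_1m;c)$. Rename $k_1m$ as $m$ and $n/k_2$ as $n$. We obtain $K^{O(1)}$ sums of the same shape with $k=1$, with new coefficients of norm $O(K^{O(1)})$ and with the condition $(c,k_1)=1$.

\medskip
Step 3: Open $\nu(c)$ as a sum over $q\mid c$. Replace the indicator of $(d,c)=1$ by
\[
1_{(d,q)=1}\sum_{l\mid(d,c),\ l\le K'}\mu(l).
\]
The difference is $O(T^\ve)$ and is supported on $(d,c)>K'$. Consider the range $(d,c)\asymp L_0$, where $L_0\ll C$. By \eqref{eq:H3} and the hybrid forms of \eqref{eq:LS1} and \eqref{eq:LS2}, the $n$-sum and the $m$-sum have masses
\[
\ll K^{O(1)}(VC^2/L_0+L_0N^\star),\qquad\ll K^{O(1)}(VC^2/L_0+M^\star).
\]
In the second bound we used $\sum_g\|\alpha^{(g)}\|^2\ll T^\ve\|\alpha\|^2$. So the error is $O(K^{O(1)}N/K'+T^{5/4+O(\eta)})$. This is $O(N/K)$ if $K'$ is a suitable power of $K$, independent of $B$.

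For $l\le K'$ replace $(d,c)$ by $(ld,lc)$ and apply \eqref{eq:Klift}. Then replace $d$ by $l_1d$, rename $l_1n$ as $n$, and expand the $\GL_3$ coefficients by \eqref{eq:Hecke}. Since $k,l<R$, the new modulus is still divisible by $q$, the condition $(d,q)=1$ is unchanged, and the other coprimality conditions involve only $c_1=c/q$.

\medskip
We conclude that, up to $O(NK^{-1/8})$, the sum $\widetilde S$ is a linear combination of $K^{O(1)}$ sums
\begin{multline}\label{eq:T}
\mathcal T=\frac1{Z^2}\sum_{c_1}\xi_{c_1}\sum_n\beta_n\sum_{q\in\CP}\omega\Big(\frac c{LP}\Big)\sum_{\substack{d\,(c)\\(d,q)=1}}e\Big(\frac{nd}c\Big)\\
\times\int\upsilon(Hx)\mathcal F(d,c;x)\,\psi_x^\flat\Big(\frac{bn}{c^2}\Big)\nd x,\qquad c=c_1q,
\end{multline}
with coefficients $O(K^{O(1)})$. Here
\[
\mathcal F(d,c;x)=\frac1{\sqrt c}\sum_{l\mid m}\frac{A(|m|/l,1)}{\sqrt{|m|}}\,\Omega(m)S(d,m;c)\,\psi_x^\sharp\Big(\frac{b'm}{c^3}\Big).
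\]
The numbers $b,b',l$ and $C_1/L$ lie between $K^{-O(1)}$ and $K^{O(1)}$. We have $|\xi_{c_1}|\le1$ and $\|\beta\|\le1$, and $\beta$ is supported on $T\lesssim|n|\le K^{O(1)}Z^2T$. The weight $\Omega$ is supported on $|m|\approx P^3$ and satisfies $m^j\Omega^{(j)}(m)\ll_j1$.

\section{Application of Poisson}

We now deduce Proposition \ref{prop:tilde} from Proposition \ref{prop:off}. Apply Cauchy's inequality to \eqref{eq:T} in $(c_1,n)$, using a smooth majorant $\Omega_0$ of the range of $n$. Open the square, write $c=c_1q$ and $c'=c_1q'$, and apply Poisson summation in $n$. The dual variable $h$ runs over
\begin{equation}\label{eq:h}
h\equiv dq'-d'q\pmod{c_1qq'},
\end{equation}
with the weight
\begin{equation}\label{eq:weight}
\int\Omega_0(y)\,\psi_x^\flat\Big(\frac{by}{c^2}\Big)\overline{\psi_{x'}^\flat\Big(\frac{by}{c'^2}\Big)}\,e\Big(\frac{hy}{c_1qq'}\Big)\nd y.
\end{equation}
Thus $|\mathcal T|^2\ll K^{O(1)}Z^{-4}C_1(\mathcal Z+|\mathcal N|)$, where $\mathcal Z$ and $\mathcal N$ are the contributions of $h=0$ and $h\ne0$.

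\subsection{Treating the Zero Frequency}
Since $(d,q)=1$, the congruence \eqref{eq:h} with $h=0$ forces $q=q'$ and $d=d'$. By \eqref{eq:H2}, \eqref{eq:H3} and Lemma \ref{lem:LS},
\[
\mathcal Z\ll K^{O(1)}Z^2T\sum_c\sum_{d\,(c)}\int_{|x|\le1/H}|\mathcal F(d,c;x)|^2\nd x\ll K^{O(1)}Z^4TN.
\]
The contribution to $|\mathcal T|^2$ is $O(K^{O(1)}N^2/Z)$.

\subsection{Treating the Other Frequencies}
The factors $|y|^{it}$ in the two transforms in \eqref{eq:weight} combine to the constant $(q'/q)^{2it}$. By \eqref{eq:H1} and $c_1qq'\approx T$, the integral is negligible unless $|h|\lesssim1$. In that case, together with the factors $\omega$, it equals $TN$ times a tame function of $c_1/L$.

Since $(q,q')\mid h$ and $|h|<R$, we must have $(q,q')=1$. The conditions $(d,q)=(d',q')=1$ then follow from \eqref{eq:h} and may be dropped. Detecting \eqref{eq:h} by additive characters gives
\[
\frac1{\sqrt{cc'}}\sum_{d,d'}S(d,m;c)S(d',m';c')=\frac1{\sqrt{qq'}}\sumx_{n\,(c_1qq')}e\Big(\frac{hn}{c_1qq'}+\frac{m\bar n}c-\frac{m'\bar n}{c'}\Big).
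\]
Split $m,m'$ by sign and into smooth dyadic ranges. Separate them from $c,c'$ by \eqref{eq:Mellin}, truncated at $|s|\lesssim1$. Each of the two sums becomes $\sqrt N$ times a superposition, of total weight $\lesssim1$, of $\GL_3$ sums. Proposition \ref{prop:off} now gives
\[
\mathcal N\lesssim H^{-2}\cdot N\cdot TN\cdot P^6R^{-\delta_1}\lesssim TP^6R^{-\delta_1}.
\]
Since $C_1TP^6\approx N^2$, we have proved
\[
|\mathcal T|^2\ll N^2\big(K^{O(1)}Z^{-1}+T^{O(\eta)}R^{-\delta_1}\big).
\]
Proposition \ref{prop:tilde} follows when $B$ is large and $\eta$ is small in terms of $B$ and $\varrho$.

\section{Analysis by Poincar\'e Series}

The rest of the paper proves Proposition \ref{prop:off}.

\subsection{A Vector-Valued Formulation}
Let $\Gamma=\SL_2(\BZ)$, and let $\Gamma_\infty$ be generated by $\mathrm n=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The entries of $\gamma\in\Gamma$ are denoted by $a,b,c,d$. For squarefree $q$ let $\CH_q=\ell^2(\mathbb P^1(\BZ/q\BZ))$, with the counting measure and the unitary action $(\gamma z)(j)=z(\gamma^{-1}j)$.

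For a function $u$ on $\BR/\BZ$ define $u_q(\xi)\in\CH_q$ by
\[
u_q(\xi)(j)=u\big((\xi-j)/q\big),\qquad j\in\BZ/q\BZ,
\]
and by zero at the other points. Then $u_q(\xi+1)=\mathrm n\,u_q(\xi)$; we call a function with this property \emph{equivariant}. For $c\ne0$ and $n=cj+d$, one checks from $ad-bc=1$ that
\begin{equation}\label{eq:coord}
u_q(a/c)(\gamma j)=1_{(n,q)=1}\,u(\bar n/cq),\qquad n\bar n\equiv1\ (cq).
\end{equation}

Let $s=qq'$ with $(q,q')=1$, so that $\CH_s=\CH_q\otimes\CH_{q'}$. Put $\CE(\xi)(j)=s^{-1/2}e(h(\xi-j)/s)$ for $j\in\BZ/s\BZ$, and zero elsewhere. Abbreviate $W(c)=W_{q,q'}(c/L)$. By \eqref{eq:coord}, the term $(q,q')$ in Proposition \ref{prop:off} is the modulus of
\[
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma/\Gamma_\infty}W(c)\big\langle\Psi(a/c),\gamma\CE(-d/c)\big\rangle,\qquad\Psi=u_q\otimes\overline{v_{q'}}.
\]
The frequencies of $\Psi$ are bounded by some $\Lambda\approx L$ independent of $q,q'$. Hence $\Psi=\kappa*\Psi$, where $\widehat\kappa(y)$ is a fixed smooth even cutoff function of $y/\Lambda$, equal to $1$ for $|y|\le\Lambda$.

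This allows rough cutoffs. For arbitrary measurable $u,v\ll T^{O(1)}$ on $\BR/\BZ$ and measurable $\CX\subset\BR/\BZ$, put $\Psi=1_\CX\,u_q\otimes\overline{v_{q'}}$ and define
\begin{gather*}
\FO(u,v;\CX)=\sum_{(q,q')=1}\Big|\sum_\gamma W(c)\big\langle(\kappa*\Psi)(a/c),\gamma\CE(-d/c)\big\rangle\Big|,\\
\mu_u(\xi)=P^{-2}\sum_{q\in\CP}\|u_q(\xi)\|^2.
\end{gather*}
Then $\int\mu_u\ll\int|u|^2$. We must bound $\FO(u,v;\BR/\BZ)$ for $\GL_3$ sums $u,v$.

\begin{lem}\label{lem:triv}
We have $\FO(u,v;\CX)\lesssim P^6(\int_\CX\mu_u)^{1/2}(\int_\CX\mu_v)^{1/2}$.
\end{lem}

\begin{proof}
Fix $\gamma$ and $\xi$. By the Chinese remainder theorem, $|\langle u_q(\xi)\otimes\overline{v_{q'}(\xi)},\gamma\CE(-d/c)\rangle|$ is a product of two unitarily normalized Fourier coefficients. The first is that of $j\mapsto u_q(\xi)(\gamma j)$ at the frequency $h\overline{q'}$ modulo $q$, and the second is analogous. For fixed $q$ each frequency arises from at most four $q'$. By Cauchy and Parseval, the sum over $q,q'$ is $O(P^2\sqrt{\mu_u(\xi)\mu_v(\xi)})$.

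Finally, the spacing of Farey fractions gives $\sum_{a/c}|\kappa(a/c-\xi)|\lesssim L^2$, the sum being over all reduced fractions with $c\asymp L$.
\end{proof}

\subsection{Unfolding}
For $Y\ge1$ and a non-negative function $g(\gamma,\xi)$ define
\[
\CR_Y[g]=\frac1Y\int_0^1\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma\\c\ll Y,\ c\xi+d\asymp1}}g(\gamma,\xi)\nd\xi,
\]
with sufficiently large absolute constants in the conditions. For $g\ge0$ on $\BR/\BZ$,
\begin{equation}\label{eq:marg}
\CR_Y[g(\xi)]+\CR_Y[g(\gamma\xi)]\ll\int g.
\end{equation}
Indeed each value of $c$ contributes $O(Y^{-1}\int g)$, because $\gamma\xi=a/c-1/(c(c\xi+d))$ for $c\ne0$. Put
\[
\FB(u)=\sup_{|\sigma|\le\sigma_0}P^{-2}\sum_{q\in\CP}\CR_L\big[\,|\langle u_q(\gamma\xi+\sigma),\gamma u_q(\xi+\sigma)\rangle|\,\big],
\]
where $\sigma_0=T^{O(\eta)}/L$ with a large enough constant in the exponent.

\begin{lem}\label{lem:spec}
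We have $\FO(u,v;\CX)\lesssim P^6\big(\FB(u)\sup_\CX\mu_v\big)^{1/2}+1$.
\end{lem}

\begin{proof}
For $g\in\SL_2(\BR)$ let $\mathbf x(g)=(x_1,x_2)$ be its bottom row and $\xi=g\infty$. Then $\mathrm d\xi\nd x_1\nd x_2$ is a Haar measure. Let $\Psi$ be equivariant, and let $|\varphi|\le1$ be supported on $x_1\asymp\sqrt L$, $x_2\ll\sqrt L$. Define
\[
\mathrm P[\Psi,\varphi](g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\varphi(\mathbf x(\gamma g))\,\gamma^{-1}\Psi(\gamma g\infty).
\]
This function satisfies $\mathrm P(\gamma g)=\gamma\mathrm P(g)$ and has compact support modulo $\Gamma$. With $\rho=c\xi+d$, the bottom row of $\gamma g$ is $\mathbf x'=(\rho x_1,\rho x_2-c/x_1)$. Unfolding the inner product over $\Gamma\backslash\SL_2(\BR)$ gives
\begin{equation}\label{eq:unf1}
\langle\mathrm P[\Psi_1,\varphi_1],\mathrm P[\Psi_2,\varphi_2]\rangle=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\int_0^1\langle\Psi_1(\gamma\xi),\gamma\Psi_2(\xi)\rangle\,\mathcal J(c,\rho)\nd\xi.
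\end{equation}
Here $\mathcal J(c,\rho)=\int\varphi_1(\mathbf x')\overline{\varphi_2(\mathbf x)}\nd\mathbf x$ is $O(L)$, and it vanishes unless $c\ll L$ and $\rho\asymp1$. The terms with $c\ne0$ add up to
\begin{equation}\label{eq:unf2}
\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma/\Gamma_\infty\\c\ne0}}\frac1{|c|}\int\Big\langle\Psi_1\Big(\frac ac-\frac1{c\rho}\Big),\gamma\Psi_2\Big(\frac{\rho-d}c\Big)\Big\rangle\mathcal J(c,\rho)\nd\rho.
\end{equation}

First take $\Psi_1=\Psi_2=\CE$. Translation multiplies $\CE$ by a scalar. By \eqref{eq:coord}, the sum over the double cosets with a given $c$ has modulus $|S(h,h;|c|s)|/s$. Weil's bound and $L\approx s$ give
\begin{equation}\label{eq:P2}
\|\mathrm P[\CE,\varphi]\|^2\lesssim L+\sum_{1\le c\ll L}\frac Lc\frac{\sqrt{cs}}s\lesssim L.
\end{equation}
Next take $\Psi_1=\Psi_2=\Psi(\cdot+\sigma)$ with $\Psi=1_\CX\,u_q\otimes\overline{v_{q'}}$ and $|\sigma|\le\sigma_0$. The inner product in \eqref{eq:unf1} factors. We bound the factor belonging to $q'$ by Cauchy's inequality, and obtain
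\begin{equation}\label{eq:P1}
\sum_{q,q'}\|\mathrm P[\Psi(\cdot+\sigma),\varphi]\|^2\ll L^2P^4\,\FB(u)\sup_\CX\mu_v.
\end{equation}

It remains to express our sum through these series. Fix $\omega_1\in C_c^\infty(1,2)$ of integral $1$. Regard $c=x_1'x_2-x_2'x_1$ and $\rho=x_1'/x_1$ as functions of $(\mathbf x',\mathbf x)$, and put
\[
\Xi(y,\mathbf x',\mathbf x)=\widehat\kappa(y)\,\frac cLW(c)\,e\Big(\frac y{c\rho}+\frac{h\rho}{cs}\Big)\omega_1(\rho)\,\omega_1\Big(\frac{x_1}{\sqrt L}\Big)\omega_1\Big(\frac{x_2}{\sqrt L}\Big).
\]
In the variables $y/\Lambda$, $\mathbf x'/\sqrt L$, $\mathbf x/\sqrt L$, this function has bounded support, and each derivative costs $T^{O(\eta)}$. By Fourier inversion,
\[
\Xi=\int e(y\sigma)\varphi_1(\mathbf x')\overline{\varphi_2(\mathbf x)}\nd\mathrm m(\sigma,\varphi_1,\varphi_2),
\]
where each $\varphi_i$ is a fixed cutoff times a plane wave. The measures $\mathrm m$ for the various $q,q'$ are dominated by a single measure of total mass $\lesssim1$, which is negligible on $|\sigma|>\sigma_0$. We claim that
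\[
\sum_\gamma W(c)\big\langle(\kappa*\Psi)(a/c),\gamma\CE(-d/c)\big\rangle=\int\big\langle\mathrm P[\Psi(\cdot+\sigma),\varphi_1],\mathrm P[\CE,\varphi_2]\big\rangle\nd\mathrm m.
\]
Both sides are continuous in $\Psi$ for the $L^2$ norm. So it suffices to take one Fourier component $\Psi_ye(y\xi)$, $y\in s^{-1}\BZ$, which is again equivariant. The terms with $c=0$ disappear because $\Xi$ vanishes there. In \eqref{eq:unf2} the two shifts produce the phase $e(-y/c\rho-h\rho/cs)$, which cancels the phase in $\Xi$. Integration over $\rho$ and $\mathbf x$ leaves $\widehat\kappa(y)W(c)$, as claimed.

The lemma now follows from Cauchy's inequality, \eqref{eq:P2} and \eqref{eq:P1}, since $P\sqrt L\cdot LP^2\approx P^6$.
\end{proof}

\begin{lem}\label{lem:drop}
Let $u^*(\theta)=\sup_{|\sigma|\le\sigma_0/P}|u(\theta+\sigma)|$ and $L_1=LP/R$. Then
\begin{gather}
\FB(u)\ll\frac1L\int|u|^2+\CR_{LP}[u^*(\gamma\xi)u^*(\xi)],\label{eq:B1}\\
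\FB(u)\ll\frac1L\int|u|^2+\frac1R\max_r\CR_{L_1}\Big[\sup_{|\sigma|\le\sigma_0R/P}|\langle u_r(\gamma\xi+\sigma),\gamma u_r(\xi+\sigma)\rangle|\Big],\label{eq:B2}
\end{gather}
where $r$ runs over the primes in $(R,2R]$.
\end{lem}

\begin{proof}
The first term in each bound accounts for $c=0$, so let $c\ne0$. Let $q=q_1q_2$. The inner product in $\FB(u)$ is
\[
\sum_{\substack{j\,(q)\\(cj+d,q)=1}}u\Big(\frac{\gamma\xi+\sigma-\gamma j}q\Big)\overline{u\Big(\frac{\xi+\sigma-j}q\Big)}.
\]
Split it according to the class $j_1\in[0,q_1)$ of $j$ modulo $q_1$, and let $j_1'\equiv\gamma j_1\ (q_1)$. Put
\[
D_j=\begin{pmatrix}1&-j\\0&q_1\end{pmatrix},\qquad\gamma_1=D_{j_1'}\gamma D_{j_1}^{-1},\qquad\xi_1=D_{j_1}\xi.
\]
Then $\gamma_1\in\Gamma$ has bottom row $(cq_1,cj_1+d)$, and the value of $c\xi+d$ is unchanged. The part belonging to $j_1$ equals
\[
g(\gamma_1,\xi_1)=\langle u_{q_2}(\gamma_1\xi_1+\sigma/q_1),\gamma_1u_{q_2}(\xi_1+\sigma/q_1)\rangle.
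\]
As $\xi$ and $j_1$ vary, $\xi_1$ covers a unit interval once, and $\mathrm d\xi=q_1\nd\xi_1$. So $q$ contributes at most $P^{-2}q_1^2\,\CR_{Lq_1}[1_{q_1\mid c,\ c\ne0}\,|g|]$.

Take $q_1=q$ for \eqref{eq:B1} and $q_1=p$ for \eqref{eq:B2}. In both cases a non-zero $c$ has $O(1)$ admissible divisors $q_1$.
\end{proof}

\subsection{Reduction by $\Gamma$}\label{sec:red}
Fix $Y\ge P^2$, $1\le K_0\le R$ and a positive integer $l\lesssim1$. Let $\mathcal D$ be the set of matrices in $\Gamma$ with
\[
\sqrt Y/K_0<c\le\sqrt Y,\qquad0<d\le c,\qquad|a/c|\le l+1.
\]
It has $\lesssim Y$ elements, and the fractions $\fd\infty$, $\fd\in\mathcal D$, are $1/Y$-spaced.

Call $\xi\in[0,1]$ \emph{good} if $l\xi$ is at distance $\lesssim1/Y$ from a point outside $\FM(Y,K_0)$. We can then choose $\fd(\xi)\in\mathcal D$ with $|cl\xi-a|\lesssim Y^{-1/2}$. Put
\[
g_\xi=\begin{pmatrix}Y^{-1/2}&l\xi Y^{1/2}\\0&Y^{1/2}\end{pmatrix},\qquad\mathrm D=\begin{pmatrix}l&0\\0&1\end{pmatrix}.
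\]
Since $dl\xi-b=1/c+(d/c)(cl\xi-a)$, the entries of $\fd(\xi)^{-1}g_\xi$ are $\lesssim K_0$.

Consider a pair $(\gamma,\xi)$ occurring in $\CR_Y$, with $\gamma$ normalized by $\gamma\xi\in[0,1)$, and suppose that $\xi$ and $\gamma\xi$ are good. The matrix $g_{\gamma\xi}^{-1}\mathrm D\gamma\mathrm D^{-1}g_\xi$ is lower triangular with entries $1/\rho$, $c/lY$, $\rho$, so it is bounded. Put
\[
\fd=\fd(\xi),\qquad\fd'=\fd(\gamma\xi),\qquad\fm=\fd'^{-1}\mathrm D\gamma\mathrm D^{-1}\fd.
\]
The entries of $\fm$ lie in $l^{-1}\BZ$ and are $\lesssim K_0^2$. The triple $(\fd,\fd',\fm)$ determines $\gamma$ and confines $\xi$ to an interval of length $\lesssim K_0/Y$. Hence, if $g\ge0$ is supported on such pairs,
\begin{equation}\label{eq:pairs}
\CR_Y[g]\lesssim\frac{K_0^9}{Y^2}\max_\fm\sum_{\fd,\fd'\in\mathcal D}\sup g,
\end{equation}
the supremum being over the pairs $(\gamma,\xi)$ that belong to $(\fd,\fd',\fm)$.

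\section{Further Analysis for the $\GL_3$ Sums}

Complex conjugation of $u$ changes neither $\FB(u)$ nor $\mu_u$. So, replacing $\phi$ by its dual when necessary, we may assume from now on that a $\GL_3$ sum is $u(\theta)=u_0(l\theta)$ with $u_0=M^{-1/2}F$, where $F$ is as in Lemma \ref{lem:mean} with $X=M\approx P^3$.

Let $r\in(R,2R]$ be prime, and use \S\ref{sec:red} with $Y=L_1$. For $\fd\in\mathcal D$ put
\[
z_\fd=\fd^{-1}(u_0)_r(\fd\infty)\in\CH_r.
\]
This vector depends only on the bottom row of $\fd$. The large sieve gives
\begin{equation}\label{eq:z}
\sum_{\fd\in\mathcal D}\|z_\fd\|^2\lesssim L_1r.
\end{equation}
The key point is that no single direction carries much of this sum.

\begin{lem}\label{lem:spread}
Suppose that the weight in $u_0$ is $J$-smooth, with $K_0\le J\le R$. If $\varrho$ is small enough, then for an absolute $\delta_2>0$ and every unit vector $g\in\CH_r$,
\[
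\sum_{\fd\in\mathcal D}|\langle z_\fd,g\rangle|^2\lesssim J^{O(1)}L_1r^{1-\delta_2}.
\]
\end{lem}

\begin{proof}
Put $Q=\sqrt{L_1}$, so that $Q^2r\approx M$. It suffices to sum over the bottom rows $(c,d)$. By \eqref{eq:coord},
\[
z_\fd(j)=1_{r\nmid d+jc}\ u_0\big(\overline{d+jc}/cr\big),\qquad j\in\BZ/r\BZ.
\]
The remaining coordinate is $z_\fd(\infty)=1_{r\nmid c}\,u_0(a\bar r/c)$. By Lemma \ref{lem:mean} with $x=0$, it contributes $\lesssim J^3Q^2$.

Apply \eqref{eq:V3} with modulus $cr$, and let $K_1<r$ be a small power of $r$. By Lemma \ref{lem:mean}, the terms $k\ge K_1$ contribute $\lesssim J^3Q^2rK_1^{-2/7}$. For $k<K_1$ write $c=kc_0$ and $c'=rc_0$. Make dyadic partitions and separate the variables by \eqref{eq:Mellin}. At the cost of a factor $\lesssim(JK_1)^{O(1)}$, we are left with
\[
\sum_{c_0\asymp C_0}\ \sumx_{0<d\le c}\Big|\sum_{\substack{j\,(r)\\r\nmid d+jc}}\overline{g(j)}\,\CK(\alpha;d+jc,c')\Big|^2.
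\]
Here $Q/JK_1\ll C_0\le Q$, and $\alpha_m$ is $A(|m|,k)/\sqrt{|m|}$ times a $T^\ve J$-smooth function of $\pm m/M'$, with $M'\lesssim J^3r^2Q$. By \eqref{eq:Hecke} and Miller's bound,
\begin{equation}\label{eq:sup}
\sup|\widehat\alpha|^2\ll R^{O(1)}Q^{1/2}.
\end{equation}

At most one $j$ is excluded from the inner sum. By \eqref{eq:LS2} with $l=r$ and by \eqref{eq:alpha}, restoring it costs $\lesssim K_1^2Q^2r^{5/7}$. The completed sum is
\[
\frac1{\sqrt{c'}}\sumx_{y\,(c')}\widehat\alpha\Big(\frac y{c'}\Big)\check g(k\bar y)\,e\Big(\frac{d\bar y}{c'}\Big),\qquad\check g(x)=\sum_{j\,(r)}\overline{g(j)}\,e\Big(\frac{jx}r\Big),
\]
and $\sum_{x\,(r)}|\check g(x)|^2\le r$. By positivity, we insert a smooth majorant $\omega_2(c_0/C_0)$ and sum over all integers $d$ with the weight $h_0(d/Q)$. Poisson summation gives
\begin{equation}\label{eq:dual}
\sum_{c_0}\omega_2\Big(\frac{c_0}{C_0}\Big)\frac Q{c'}\sum_{h\ll r}\widehat h_0\Big(\frac{hQ}{c'}\Big)\sumx_{\substack{y,y'\,(c')\\\bar y'\equiv\bar y+h}}\widehat\alpha\Big(\frac y{c'}\Big)\overline{\widehat\alpha\Big(\frac{y'}{c'}\Big)}\,\check g(k\bar y)\overline{\check g(k\bar y')}.
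\end{equation}

\emph{The term $h=0$.} Split $y$ into classes $y_0$ modulo $r$ and drop the condition $(y,c_0)=1$. This term is at most $Q$ times the maximum over $y_0$ of
\[
\sum_{c_0}\frac{\omega_2(c_0/C_0)}{c_0}\sum_{\substack{y\,(c')\\y\equiv y_0\,(r)}}\Big|\widehat\alpha\Big(\frac y{c'}\Big)\Big|^2=\sum_je\Big(\frac{jy_0}r\Big)\int|\widehat\alpha(\theta)|^2\sum_{c_0}\omega_2\Big(\frac{c_0}{C_0}\Big)e(-jc_0\theta)\nd\theta.
\]
Only $j\ll M'/C_0\ll R^{O(1)}$ contribute. For $j\ne0$ the inner sum has bounded $L^1$ norm. By \eqref{eq:alpha} and \eqref{eq:sup}, the term $h=0$ is $\lesssim K_1Q^2+R^{O(1)}Q^{3/2}$.

\emph{The terms $h\ne0$.} Fix $h$ and the reduced class $y_0$ of $y$ modulo $r$. The factors $\check g$ are then constant. The congruence in \eqref{eq:dual} is equivalent to
\begin{equation}\label{eq:hyp}
(1+hy)(1-hy')\equiv1\pmod{hc'}.
\end{equation}
In any solution of \eqref{eq:hyp}, each of $y,y'$ determines the other, and $(y,c')=(y',c')$. Detect $(y,c_0)=1$ by $\sum_{\ell\mid(y,c_0)}\mu(\ell)$, and let $E$ be a small power of $Q$.

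For $\ell>E$ use Cauchy's inequality and sort the terms by $\ell'=(y,c')$. By the large sieve and \eqref{eq:sup}, they contribute
\[
\ll R^{O(1)}\sum_{\ell'>E}\min\big(Q^2/\ell'^2+Q,\ Q^{5/2}/\ell'^2\big)\ll R^{O(1)}(Q^2/E+Q^{7/4}).
\]

For $\ell\le E$, the modulus $\tilde c=|h|c'$ runs over the multiples of $\tilde q=|h|\ell r$. The variable $x=1+hy$ runs over the units modulo $\tilde c$ in one fixed class modulo $\tilde q$. Moreover,
\[
\widehat\alpha(y/c')\overline{\widehat\alpha(y'/c')}=\sum_{m,n}\alpha_m\overline{\alpha_n}\,e\Big(\frac{mx+n\bar x}{hc'}\Big)e\Big(-\frac{m+n}{hc'}\Big).
\]
Detect the class of $x$ by characters modulo $\tilde q$, and absorb the last exponential into the weight. Since $m,n$ have the same sign, Lemma \ref{lem:Kuz} applies and gives $(RE)^{O(1)}Q^{9/5}$.

So the terms $h\ne0$ contribute $O(R^{O(1)}Q^{2-\delta_3})$ for an absolute $\delta_3>0$. This is $O(Q^2)$ if $\varrho$ is small. Altogether the sum in the lemma is
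\[
\lesssim J^{O(1)}Q^2\big(rK_1^{-2/7}+K_1^{O(1)}r^{5/7}\big),
\]
which suffices for a small enough power $K_1$ of $r$.
\end{proof}

\begin{cor}\label{cor:B}
For a $\GL_3$ sum $u$ we have $\FB(u)\lesssim R^{-\delta_4}$, with an absolute $\delta_4>0$.
\end{cor}

\begin{proof}
We estimate the term $\CR_{L_1}[\,\cdot\,]$ in \eqref{eq:B2}. By Cauchy's inequality, \eqref{eq:marg} and Corollary \ref{cor:major}, the pairs for which $l\xi$ or $l\gamma\xi$ lies in $\FM(L_1,K_0)$ contribute $\lesssim rK_0^{-1/2}$.

For the other pairs we use \eqref{eq:pairs}. Since $l<r$, the matrices $\mathrm D$ and $\fm$ act unitarily on $\CH_r$, and $u_r(\xi)=\mathrm D^{-1}(u_0)_r(l\xi)$. With $z_\fd(\sigma)=\fd^{-1}(u_0)_r(\fd\infty+\sigma)$, we get
\[
\langle u_r(\gamma\xi+\sigma),\gamma u_r(\xi+\sigma)\rangle=\langle z_{\fd'}(\sigma_1),\fm\,z_\fd(\sigma_2)\rangle,\qquad|\sigma_1|,|\sigma_2|\lesssim K_0/L_1.
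\]
Sobolev's inequality replaces the supremum over $\sigma_1,\sigma_2$ by an average, at a cost $\lesssim K_0^{O(1)}$, and may replace $u_0$ by $u_0'/M$ in either vector. Fixed shifts $\sigma_i$ can be absorbed into the weights. Up to factors $\lesssim1$, these become $J$-smooth with $J\approx K_0$. By Cauchy's inequality, Lemma \ref{lem:spread} and \eqref{eq:z},
\[
\sum_{\fd,\fd'}|\langle z_{\fd'}(\sigma_1),\fm\,z_\fd(\sigma_2)\rangle|\lesssim K_0^{O(1)}L_1^2\,r^{1-\delta_2/2}.
\]
Hence $\FB(u)\lesssim K_0^{-1/2}+K_0^{O(1)}R^{-\delta_2/2}$. Take for $K_0$ a small power of $R$.
\end{proof}

\section{Proof of Proposition \ref{prop:off}}

Now let $K_0=R^{\delta_4/15}$, and define
\[
\CX=\{\xi:\ \mu_u(\xi)+\mu_v(\xi)>K_0^{14}\}.
\]
This set has measure $\lesssim K_0^{-14}$. By Lemma \ref{lem:spec} and Corollary \ref{cor:B}, its complement contributes $\lesssim P^6K_0^{-1/2}$ to $\FO$. It remains to bound $\FO(u,v;\CX)$.

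Split $u=u^{[1]}+u^{[2]}+u^{[3]}$ by restricting $u$ to three sets:
\begin{itemize}
\item[(1)] $l\theta\in\FM(LP,K_0)$;
\item[(2)] $l\theta\notin\FM(LP,K_0)$ and $|u(\theta)|^2\le PK_0^{12}$;
\item[(3)] $l\theta\notin\FM(LP,K_0)$ and $|u(\theta)|^2>PK_0^{12}$.
\end{itemize}
Split $v$ in the same way.

For the first part, Corollary \ref{cor:major} gives $\int\mu_{u^{[1]}}\lesssim K_0^{-1}$.

For the second part let $g=|u^{[2]}|^2$, with Fourier coefficients $\widehat g(n)$. Then
\[
\mu_{u^{[2]}}(\xi)=P^{-2}\sum_{q\in\CP}q\sum_n\widehat g(qn)e(n\xi).
\]
The constant term is $\lesssim1$. Since $g$ has total variation $T^{O(1)}$, the frequencies beyond a large power of $T$ contribute $O(1)$ to the mean square. Each remaining non-zero frequency of $g$ has $O(1)$ divisors in $\CP$. By Cauchy's inequality in $q$, the non-constant part has mean square
\[
\ll1+P^{-1}\int g^2\lesssim K_0^{12}.
\]
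Hence $\int_\CX\mu_{u^{[2]}}\lesssim K_0^{-14}+K_0^{-7}K_0^6\ll K_0^{-1}$.

By Lemma \ref{lem:triv}, it follows that
\[
\FO(u,v;\CX)\lesssim\FO(u^{[3]},v^{[3]};\CX)+P^6K_0^{-1/2}.
\]

For the third part we first show that $\mu_{u^{[3]}}\lesssim P$ everywhere. Suppose that $\theta=(\xi-j)/q$ and $\theta'=(\xi-j')/q'$, with $q\ne q'$, satisfy $\|\theta-\theta'\|\le P^{-3}$. Then $\|(q-q')l\theta\|\lesssim P^{-2}$ and $0<|q-q'|\le4P$, so $l\theta\in\FM(LP,K_0)$. Thus the points $(\xi-j)/q$ that lie in the support of $u^{[3]}$ are $P^{-3}$-spaced. The large sieve gives $\mu_{u^{[3]}}\lesssim P^{-2}\cdot P^3$. The same holds for $v^{[3]}$.

Next we estimate $\FB(u^{[3]})$ by \eqref{eq:B1} and \eqref{eq:pairs}, with $Y=LP$. Every point at which $(u^{[3]})^*$ is non-zero is good. Let $m_\fd$ be the supremum of $|u^{[3]}(\theta)|$ over $|l\theta-\fd\infty|\lesssim K_0/Y$. These intervals overlap $\lesssim K_0$ times, so the large sieve gives $\sum_\fd m_\fd^2\lesssim K_0Y$. Each non-zero $m_\fd$ exceeds $\sqrt PK_0^6$. Therefore $\sum_\fd m_\fd\lesssim YP^{-1/2}K_0^{-5}$, and
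\[
\FB(u^{[3]})\lesssim\frac1L+\frac{K_0^9}{Y^2}\Big(\sum_\fd m_\fd\Big)^2\lesssim\frac1{PK_0}.
\]
Lemma \ref{lem:spec} now gives $\FO(u^{[3]},v^{[3]};\CX)\lesssim P^6K_0^{-1/2}$.

This proves Proposition \ref{prop:off} with $\delta_1=\delta_4/30$, and completes the proofs of Theorems \ref{thm:sum} and \ref{thm:main}.

\end{document}
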